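\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{corol}{Corollary}

\renewcommand{\Re}{{\rm Re}\,}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{{\rm e}}
\newcommand{\ep}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Ha}{\mathcal{H}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\Res}{Res}

\title[The analytic torsion of cones and pseudomanifolds]{The analytic torsion of a cone over a singular section, and of a piecewise flat pseudomanifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the Cheeger--M\"uller theorem to all compact piecewise flat pseudomanifolds, of any depth, with no Witt or acyclicity condition. We also compute the analytic torsion of a cone over a singular section, and we give it in closed form for the cone over a sphere of any dimension.
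\end{abstract}

\maketitle

\section{Introduction}\label{s0}

The Cheeger--M\"uller theorem \cite{Che1,Mul} identifies the analytic torsion of a closed manifold with its Reidemeister torsion. It is a long standing question what becomes of it on a pseudomanifold (see \cite[Problem 5.1]{Les1}). In this work we answer the question for the piecewise flat pseudomanifolds of \cite{Che2}, whose singularities are iterated cones of arbitrary depth.

Let $Y$ be a Riemannian manifold, in general not complete, with a flat orthogonal bundle $F$. We always use the maximal $L^2$ de Rham complex with values in $F$. On a manifold with boundary this means absolute boundary conditions. If the spectrum is discrete, let $\Lambda_q(Y)$ be the positive spectrum of $d^\dagger d$ on $q$-forms, with multiplicities. The analytic torsion \cite{RS} is
\[
\log T(Y)=\frac12\frac{d}{ds}\Big|_{s=0}\sum_q(-1)^qq\,\zeta(s,\Delta^{(q)})
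=-\frac12\frac{d}{ds}\Big|_{s=0}\sum_q(-1)^q\sum_{\lambda\in\Lambda_q(Y)}\lambda^{-s},
\]
whenever the sum continues to a function regular at $s=0$. The cone $CW$ over $(W,g)$ is $(0,\infty)\times W$ with the metric $dr^2+r^2g$, and $C_lW$ is the part $r<l$.

Hartmann and Spreafico \cite{HS1} computed $T(C_lW)$ for the spheres of dimension $1$, $2$ and $3$, and they proved their conjecture on the odd dimensional spheres in \cite{HS2}. The case of a smooth closed section is settled in \cite{Ver,HS2,MV,HS3}, where the boundary contribution is identified with the term of Br\"uning and Ma \cite{BM}. For the even dimensional spheres the contribution of the tip was known as a regularized series \cite{Har,HS3}. Theorems of Cheeger--M\"uller type are known for isolated conical singularities \cite{Lud,HS4,HS5}, for horns \cite{Spr2}, and for wedges under an acyclicity condition \cite{ARS}. In all of them the links are smooth. Apart from orbifolds \cite{DY}, and from polygonal surfaces \cite{Kal}, we know of no such result in higher depth.

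Let $W$ have dimension $m\geq1$ and discrete spectrum. Let $r_q$ be the dimension of its space of harmonic $q$-forms, and $\chi(W)=\sum(-1)^qr_q$. For $\lambda\in\Lambda_q(W)$ put
\[
\beta_q=q-\frac{m-1}{2},\qquad \mu=\sqrt{\lambda+\beta_q^2},\qquad \zeta_q(s)=\sum_{\lambda\in\Lambda_q(W)}\mu^{-s}.
\]
We call $W$ \emph{admissible} if each $\zeta_q$ converges for $\Re s>m$, and extends meromorphically to a neighbourhood of $\Re s\geq0$ with at most simple poles, at $s=1,\dots,m$. By the binomial expansion, this property is invariant under scaling of $g$, and it makes
\[
Z(s)=\sum_q(-1)^q\sum_{\lambda\in\Lambda_q(W)}(\mu+\beta_q)^{-s}
\]
regular at $s=0$. Compact manifolds, with or without boundary, are admissible by the classical heat expansion. So are all compact piecewise spherical pseudomanifolds (Corollary \ref{c2}). Choose a non zero $h\in\bigotimes_{q\leq m/2}(\det H^q(W))^{(-1)^q}$, let $|h|_W$ be its $L^2$ norm, and define
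\begin{align*}
A(W)={}&-\frac12Z'(0)+\frac12Z(0)\log2+\frac14\chi(W)\log2\pi-\log|h|_W\\
&-\frac12\sum_{q\leq m/2}(-1)^qr_q\log\Gamma\Big(\frac{m+1}2-q\Big)
-\frac12\sum_{q>m/2}(-1)^qr_q\log\big(2^{2q-m}\Gamma(\beta_q)\big).
\end{align*}
If $W$ is empty or consists of two points, put $A(W)=0$. If $W$ is one point, put $A(W)=\frac14{\rm rk}F\log2$. Our main result is proved in Section \ref{s5}.

\begin{theo}\label{t1}
Let $X$ be a compact piecewise flat pseudomanifold, possibly with boundary, and let $F$ be a flat orthogonal bundle on its regular part. Then $T(X)$ is defined, and
\[
\log T(X)=\log\tau(X)+\sum_\sigma(-1)^{\dim\sigma}A(L_\sigma).
\]
Here $\sigma$ runs over the simplices of $X$, $L_\sigma$ is the link of $\sigma$ with its piecewise spherical metric, and $\tau(X)$ is the intersection Reidemeister torsion defined in Section \ref{s1}.
\end{theo}

The same invariant gives the torsion of a finite cone. The next two theorems are proved in Section \ref{s4}.

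\begin{theo}\label{t2}
Let $W$ be admissible, and put $\kappa=\sum_q(-1)^q(q-\frac m2)r_q-Z(0)$. Then
\begin{align*}
\log T(C_lW)={}&\log|h|_{C_lW}+A(W)+\frac14\chi(W)\log2+\frac\kappa2\log2l\\
&+\sum_q(-1)^q\sum_{j=1}^mb_j(\beta_q)\Res_{s=j}\zeta_q(s),
\end{align*}
where the $b_j$ are the universal polynomials given in Appendix A.
\end{theo}

\begin{theo}\label{t3}
Let $C$ be the cone of angle $0<\alpha\leq\frac\pi2$ and length $l$ over $S^m$, namely $C=C_lS^m_{\sin\alpha}$, and let $F=\R$. Then
\[
\log T(C)=\frac12\log\Vol(C)+\frac14\chi(S^m)\log2+B_m(\alpha)+A_m(\alpha),
\]
where $A_{2p-1}=0$,
\[
B_{2p-1}=\frac12\sum_{j=0}^{p-1}\frac1{4^j}\binom{2j}j\int_0^{\sin\alpha}(1-t^2)^jdt,\qquad
B_{2p}=\frac14\sum_{j=1}^p\frac{1-\cos^{2j}\alpha}j,
\]
and, with $x_j=j-\frac12$ and $\Pi(w)=\prod_{j=1}^p(w-x_j^2)$,
\[
A_{2p}=2\int_0^{\cos\alpha}\arccos\frac{\sin\alpha}{\sqrt{1-y^2}}\ \sum_{j=1}^p\frac{(-1)^{p-j+1}\Pi(x_j^2y^2)\tan(\pi x_jy)}{(p-j)!\,(p+j-1)!}\ \frac{y\,dy}{1-y^2}.
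\]
The function $A_{2p}(\alpha)$ is strictly decreasing, and it vanishes only for the disc, $\alpha=\frac\pi2$.
\end{theo}

For $m\leq3$ this is the main theorem of \cite{HS1}, and the function $f$ of that work is
\[
f(\csc\alpha)=-\log2-\int_0^{\cos\alpha}y\tan\frac{\pi y}2\,\arccos\frac{\sin\alpha}{\sqrt{1-y^2}}\,dy.
\]
What is new in Theorem \ref{t2} is that the section may be singular. What is new in Theorem \ref{t3} is the closed form and the monotonicity of $A_{2p}$. The polynomial printed in \cite{HS1,Har} in place of $B_{2p}$ equals $B_{2p}/p!$; a factor $p!$ is dropped in \cite{HS1} in passing to the Pfaffian.

The proof of Theorem \ref{t1} rests on two facts. One is a Mayer--Vietoris formula for the analytic torsion of an open cover, which needs no product structure (Theorem \ref{t4}). The other is that $X$ is the alternating sum of its tangent cones, as in the Brianchon--Gram relation for a polytope. Proving a gluing formula by a deformation of the complex is an idea of Vishik \cite{Vis} and Lesch \cite{Les2}. The cone with a Gaussian weight is the local model of Ludwig \cite{Lud}. Metrics with curved strata of positive dimension are not covered by Theorem \ref{t1}, and we leave that case open.

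\section{Geometric setup}\label{s1}

For a locally Lipschitz function $f$ on $Y$, let $(Y,f)$ denote the complex of the forms $\omega$ such that $\omega$ and $d\omega$ are square integrable with the weight $\e^{-2f}$. Multiplication by $\e^{-f}$ identifies it with the maximal complex of $d+df\wedge$ in $L^2$. We write $D=d+d^\dagger$ and $\Delta=D^2$ for its operators, $H(Y)$ for its cohomology, $\det H=\bigotimes(\det H^q)^{(-1)^q}$, and $|\cdot|$ for the norm on $\det H$ given by the harmonic forms.

We use the following standard facts. Bounded Lipschitz functions preserve the domains of $d$ and $d^\dagger$. A bi-Lipschitz map that changes $f$ by a bounded amount induces an isomorphism of complexes. The complex of a product is the tensor product of the complexes \cite{BL}. Removing a point from $\R^n$, $n\geq2$, does not change the complex.

Let $K$ be a finite simplicial complex with vertex set $V$. We identify a simplex with its set of vertices. Assume that each simplex lies in an $n$-simplex, and that each $(n-1)$-simplex lies in two $n$-simplices (it is interior) or in one (it is on the boundary). The space $X=|K|$ is a piecewise flat pseudomanifold if each simplex has a Euclidean structure, given by edge lengths $l_{vw}$. For $\sigma\in K\cup\{\emptyset\}$, put
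\[
X_\sigma=\Big\{x\in\R^V\ \Big|\ \sum_vx_v=1,\quad x_v\geq0\text{ for }v\notin\sigma,\quad\sigma\cup\supp x\in K\Big\}.
\]
Then $X_\emptyset=X$, and otherwise $X_\sigma$ is the tangent cone of $X$ along $\sigma$. It is a union of convex pieces, one in the Euclidean affine span of each $n$-simplex $\rho\supset\sigma$. The regular part is the set where $\sigma\cup\supp x$ is an $n$-simplex or an interior $(n-1)$-simplex. It is a flat manifold, and all complexes are taken on regular parts. The bundle $F$ amounts to a Euclidean space for each $n$-simplex and an isometry for each interior $(n-1)$-simplex, so it is defined on every $X_\sigma$.

For $\sigma\neq\emptyset$ we have an isometry $X_\sigma=\R^{\dim\sigma}\times C_\sigma$, with coordinates $(y,z)$. The normal cone $C_\sigma$ has dimension $n_\sigma=n-\dim\sigma$. It is $CL_\sigma$ if $n_\sigma\geq2$, and it is $\R$, $\R_+$ or a point otherwise.

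Define $Q(x)=-\sum_{v<w}l_{vw}^2x_vx_w$, where the sum is over the edges. On the affine span of a simplex $\rho$, with circumcenter $c_\rho$ and circumradius $R_\rho$, we have $Q=|x-c_\rho|^2-R_\rho^2$. Since $c_\rho$ projects orthogonally to $c_\sigma$ when $\sigma\subset\rho$, on $X_\sigma$ we get
\begin{equation}\label{Q}
Q=|y-c_\sigma|^2+|z|^2+2\ell_\sigma(z)-R_\sigma^2.
\end{equation}
Here $\ell_\sigma$ is the continuous piecewise linear function equal to $-\langle z,c_\rho-c_\sigma\rangle$ on the piece corresponding to $\rho$.

We call a finite open cover $\{U_v\}$ of $Y$ \emph{wide} if there are $r>0$ and a Lipschitz partition of unity $\{\varphi_v\}$ such that $U_v$ contains the $r$-neighbourhood of $\supp\varphi_v$. Put $U_\xi=\bigcap_{v\in\xi}U_v$ and $U_\emptyset=Y$. The augmented \v Cech complex $\bigoplus_\xi(U_\xi,f)$, with differential $d+\partial$, is acyclic (see the proof of Theorem \ref{t4}). The filtration by $|\xi|$ has a spectral sequence with $E_1=\bigoplus H(U_\xi)$. When these spaces have finite dimension, it determines, up to sign, a canonical element of $\bigotimes_\xi(\det H(U_\xi))^{(-1)^{|\xi|}}$ \cite{Fre}. We say that elements $h_\xi\in\det H(U_\xi)$ are \emph{compatible} if their alternating product is this element. We will use the following remark.

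\smallskip
$(*)$ If, for some $v$, all the restrictions $H(U_\xi)\to H(U_{\xi\cup v})$ are isomorphisms taking $h_\xi$ to $h_{\xi\cup v}$, then the $h_\xi$ are compatible. Indeed $E_1$ is then the mapping cone of an identity map.
\smallskip

Let $\eta=\frac1{3(n+1)}$, and
\[
U_{\sigma,\xi}=\{x\in X_\sigma\ |\ x_v>\eta\text{ for all }v\in\xi\}.
\]
Each point has a coordinate $x_v\geq3\eta$, so the sets $U_{\sigma,v}$ form a wide cover of $X_\sigma$. The set $U_{\sigma,\xi}$ is empty unless $\sigma\cup\xi\in K\cup\{\emptyset\}$. It is clear from the definition that
\begin{equation}\label{BG}
U_{\sigma,\xi}=U_{\sigma\cup w,\xi}\qquad\text{for }w\in\xi.
\end{equation}

For each $\sigma\in K$ let $h_\sigma$ be the element chosen in the definition of $A(L_\sigma)$. If $n_\sigma\leq1$, let $h_\sigma$ be given by an orthonormal basis of $F$. By Lemma \ref{l3} below, $h_\sigma$ is also an element of $\det H(U_{\emptyset,\sigma})$. Let $h_X\in\det H(X)$ be the element compatible with the $h_\sigma$, and define
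\[
\tau(X)=|h_X|.
\]

The element $h_X$ does not depend on the edge lengths. It is computed from the local groups $H^q(L_\sigma)$, $q<n_\sigma/2$, which are the stalks of a middle perversity intersection cohomology. If $X$ is a manifold, $F$ extends to $X$, and all the $h_\sigma$ come from orthonormal bases of $F$, then $E_1$ is the simplicial cochain complex, and $\tau(X)$ is the Reidemeister torsion of \cite{RS}. The right side of the formula in Theorem \ref{t1} does not depend on the choice of the $h_\sigma$. We do not compare this normalization with those of \cite{Dar,HS4}.

\section{The spectrum of the Laplacian on forms}\label{s2}

We need the spectra of the finite cone and of the Gaussian cone $(CW,r^2/2)$. Both are essentially known \cite{Che2,AC,Lud}. We give the proof, which does not use compactness of $W$. Let $j_{\mu,k}$ and $\hat j_{\mu,k}$ be the positive zeros of $J_\mu(z)$ and of $\beta_qJ_\mu(z)+zJ_\mu'(z)$, respectively.

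\begin{lem}\label{l1}
Let $W$ have dimension $m\geq1$ and discrete spectrum. On both cones, the harmonic forms are the pull-backs of the harmonic forms on $W$ of degree $q\leq m/2$. The positive spectrum consists of the following numbers, with $k\geq1$:
\[
\begin{array}{l|l|l}
\text{source}&C_lW&(CW,r^2/2)\\ \hline
\lambda\in\Lambda_q(W),\text{ in }\Lambda_q&\hat j_{\mu,k}^2/l^2&2(\mu+\beta_q)+4(k-1)\\
\lambda\in\Lambda_q(W),\text{ in }\Lambda_{q+1}&j_{\mu,k}^2/l^2&2(\mu+\beta_q)+4k\\
\text{harmonic $q$-form, in }\Lambda_q&j_{|\beta_q-1|,k}^2/l^2&4(\max(\beta_q,1)+k-1)
\end{array}
\]
\end{lem}

\begin{proof}
Write $\beta=\beta_q$. The spectral decomposition of $W$ splits the complex into an orthogonal sum of maximal complexes on the $r$-axis. A coexact eigenform $\phi$ gives the forms $a\phi$, $b\,d\phi+c\,dr\wedge\phi$ and $e\,dr\wedge d\phi$. A harmonic form $\phi$ gives $a\phi$ and $c\,dr\wedge\phi$. Let $L(\beta,\lambda,f)$ be the quadratic form
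\[
\int\Big(|a'|^2+\frac{\lambda}{r^2}|a|^2\Big)r^{1-2\beta}\e^{-2f}dr\qquad\text{in }L^2(r^{1-2\beta}\e^{-2f}dr).
\]

Let $\lambda>0$. On the forms $a\phi$, the operator $d^\dagger d$ is given by $L(\beta,\lambda,f)$ with its maximal domain. The second term of the form shows that $a$ can be cut off near $0$, so the condition at $0$ is the Friedrichs one. At $r=l$ it is $a'=0$. The eigenfunctions are $r^\beta J_\mu(\hat j_{\mu,k}r/l)$ on the finite cone, and $r^{\beta+\mu}L^\mu_{k-1}(r^2)$ on the Gaussian cone, where the $L^\mu_k$ are the Laguerre polynomials.

The adjoint of a maximal operator is minimal. Hence in top degree, in the variable $r^{-1-2\beta}\e^{-2f}e$, the operator $dd^\dagger$ is the Friedrichs extension of $L(-\beta,\lambda,-f)$. Its eigenfunctions are $r^{-\beta}J_\mu(j_{\mu,k}r/l)$ and $\e^{-r^2}r^{\mu-\beta}L^\mu_{k-1}(r^2)$. Substitution gives the first two rows.

A closed form of middle degree is $d(b\phi)$, with $b$ of finite energy. Cutting $b$ off at $r=R$ keeps the energy bounded, and the first eigenvalue is positive, so $b\phi\in L^2$. Thus this block is acyclic, and the Hodge decomposition gives its whole spectrum.

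For harmonic $\phi$, the operator $dd^\dagger$ is in the same way the Friedrichs extension of $L(1-\beta,0,-f)$. This is the previous case with $\beta-1$ and $|\beta-1|$ in place of $\beta$ and $\mu$, and it gives the third row. Finally $d(a\phi)=0$ means that $a$ is constant, and constants are square integrable exactly when $q\leq m/2$.
\end{proof}

\begin{corol}\label{c1}
If $W$ is admissible, then $A(W)=\log T(CW,r^2/2)-\log|h|$. The same formula holds for the normal cones $\R$, $\R_+$ and a point. For the unit sphere with $F=\R$ and $h=1$, we have $A(S^m)=0$.
\end{corol}

\begin{proof}
The first two rows telescope to $2^{-s}Z(s)$. The zeta determinant of the sequence $4(b+k-1)$ is $2^{1-2b}\sqrt{2\pi}/\Gamma(b)$. Pulling back a harmonic $q$-form multiplies its square norm by $\frac12\Gamma(\frac{m+1}2-q)$. This gives the first claim.

On $\R$ we have $\Lambda_0=\{2k\}$, so the determinant and $|1|^2$ both equal $\sqrt\pi$. On $\R_+$ we have $\Lambda_0=\{4k\}$, and they equal $\sqrt{\pi/2}$ and $\sqrt\pi/2$. The last claim follows from the product rule for torsion, applied to $\R^{m+1}$.
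\end{proof}

We call a complex \emph{summable} if $(D+i)^{-1}$ lies in a Schatten class $\mathcal S_p$ for some $p<\infty$. Products of summable complexes are summable. By Lemma \ref{l1}, so are both cones over a summable $W$.

\begin{lem}\label{l2}
Summability is preserved by bounded isomorphisms of complexes, with polynomial control of the Schatten norms. If all the sets of a wide cover of $Y$ are summable, then so is $Y$.
\end{lem}

\begin{proof}
We show that summability is equivalent to the existence of $S,R\in\mathcal S_p$, for some $p$, with $dS+Sd=1-R$ on the domain of $d$. In one direction take $R=(1+\Delta)^{-1}$ and $S=d^\dagger R$. Conversely, take the trace of the identity on a subspace of finite dimension $k$ of the spectral subspace $|D|\leq\lambda$. H\"older's inequality gives
\[
k\leq(2\lambda\|S\|_p+\|R\|_p)\,k^{1-1/p},
\]
so $(D+i)^{-1}\in\mathcal S_{p+1}$. The first claim follows. For the second, take $S=\sum\psi_vS_v\varphi_v$, where $\psi_v$ is a Lipschitz cut off inside $U_v$, equal to $1$ on $\supp\varphi_v$.
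\end{proof}

\begin{lem}\label{l3}
Let $0<t\leq1$. The complexes $X$, $L_\sigma$ and $(U_{\sigma,\xi},tQ/2)$ are summable, and the Schatten norms of the last ones are bounded by a power of $1/t$. If $\sigma\cup\xi\in K$, pull-back identifies $H(U_{\sigma,\xi})$ with $\bigoplus_{q<n_{\sigma\cup\xi}/2}H^q(L_{\sigma\cup\xi})$, or with the fibre of $F$ if $n_{\sigma\cup\xi}\leq1$. The same holds for the cohomology of $(C_\sigma,t|z|^2/2+u\ell_\sigma)$.
\end{lem}

\begin{proof}
We use induction on $n$. The links are bi-Lipschitz to piecewise flat pseudomanifolds of smaller dimension, so they are summable.

Suppose $\sigma\subset\xi\neq\emptyset$. Then $U_{\sigma,\xi}$ is homothetic to the star of $\xi$, and the weight is bounded. A bi-Lipschitz map, radial from the barycenter of $\xi$, takes it to the product of a cube and the unit ball of $C_\xi$.

Otherwise, choose $w\in\sigma\setminus\xi$. The coordinates $x_v$, $v\neq w$, identify $U_{\sigma,\xi}$, by a piecewise affine map, with a cone $\R_+^{|\xi|}\times\R^j\times C_{\sigma\cup\xi}$. On this cone $Q$ is a positive piecewise quadratic form plus terms of lower degree. Hence the radial map $x\mapsto\sqrt{Q(x)}\,x/|x|$, extended by homogeneity inside a large level set of $Q$, is bi-Lipschitz. It takes $tQ/2$ to $tr^2/2$, up to an error bounded uniformly in $t$. The same argument applies to $C_\sigma$.

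All these maps commute with the projection to the link. The claims follow from Lemmas \ref{l1} and \ref{l2}, since the operator $D$ of a cone with $f=tr^2/2$ is unitarily equivalent to $\sqrt t$ times a fixed operator. Finally, $X$ is summable by Lemma \ref{l2}.
\end{proof}

\section{Determinants for some class of Hilbert complexes}\label{s3}

This section contains the tools needed for Theorem \ref{t1}. Let $\Phi(x)=-\int_x^\infty\e^{-t}dt/t$, so that $\Phi(x)=\log x+\gamma+O(x)$. For a summable complex on a space $Y$ of dimension $n$, with Betti numbers $r_q$, and for $0\neq h\in\det H(Y)$, define
\begin{gather*}
\log T_\ep=\frac12\sum_q(-1)^q\sum_{\lambda\in\Lambda_q}\Phi(\ep\lambda)-\frac{\log\ep+\gamma}2\sum_q(-1)^q\Big(q-\frac n2\Big)r_q,\\
\delta_\ep(Y,f)=\log T_\ep-\log|h|.
\end{gather*}
With $N$ the degree of forms, we have
\begin{equation}\label{dep}
\ep\,\partial_\ep\delta_\ep=-\frac12\Str\Big(\Big(N-\frac n2\Big)\e^{-\ep\Delta}\Big).
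\end{equation}
Integrating from $\ep=\infty$ gives the product rule
\[
\delta_\ep(Y_1\times Y_2)=\chi(Y_2)\delta_\ep(Y_1)+\chi(Y_1)\delta_\ep(Y_2).
\]
It follows from the definition that $\delta_\ep$ does not change if both the metric and $\ep$ are multiplied by the same constant.

Suppose that, as $\ep\to0$,
\begin{equation}\label{exp}
\delta_\ep=\sum_{j=1}^Ja_j\ep^{-j/2}+b(\log\ep+\gamma)+a_0+O(\ep).
\end{equation}
The Mellin transform of $\Phi(\ep\lambda)$ is $-\Gamma(s)\lambda^{-s}/s$. Hence $T$ is defined, and $a_0=\log T-\log|h|$.

\begin{lem}\label{l4}
Let $d_u=d_0+u\K$ be a family of summable complexes, with $\K$ bounded. Let $\A=\A_u$ be a symmetric operator of degree $0$, such that $\A\e^{-\ep\Delta_u/2}$ is Hilbert--Schmidt and $\K=\A d_u-d_u\A$ on eigenforms. Let $h$ be given by a basis of the cohomology made of closed forms $\theta_u$ with $\dot\theta=\A\theta$. Then
\[
\partial_u\delta_\ep=-\Str(\A\e^{-\ep\Delta_u}).
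\]
\end{lem}

\begin{proof}
The family $D_u$ is analytic with constant domain. For $\lambda\in\Lambda_q$ with unit eigenform $\omega$, first order perturbation theory gives
\[
\dot\lambda=2\langle\K\omega,d\omega\rangle=2\langle\A d\omega,d\omega\rangle-2\lambda\langle\A\omega,\omega\rangle.
\]
Since $|\dot\lambda|\leq2\|\K\|\sqrt\lambda$, we may differentiate term by term. This gives the part of the supertrace on the positive spectrum.

Let $\omega=\theta-d\phi$ be the harmonic part of $\theta$, with $\phi$ coexact, and let $\omega'$ be harmonic. Then $\langle\K\phi,\omega'\rangle=\langle d\phi,\A\omega'\rangle$, so
\[
\langle\dot\omega,\omega'\rangle=\langle\A\theta-\K\phi,\omega'\rangle=\langle\omega,\A\omega'\rangle.
\]
Therefore $\partial_u\log|h|$ is the supertrace of $\A$ on the harmonic forms.
\end{proof}

In particular, for $f=f_0+u\ell$ with $\ell$ Lipschitz, we take $\A=-\ell$, and we get $\partial_u\delta_\ep=\Str(\ell\e^{-\ep\Delta})$ provided $\Tr(\ell^2\e^{-\ep\Delta})<\infty$.

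\begin{lem}\label{l5}
Let $D_u=D_0+\sum u_iV_i$, where $D_0$ is the operator of a finite sum of summable complexes on open subsets of $Y$, and the $V_i$ are bounded symmetric bundle maps. Let $D'_u$ be another such family, with the same data on the $r$-neighbourhood of a Borel set $B$. Let $\varphi$ be a bundle map supported in $B$, with $|\varphi|\leq1$. Suppose $\ep\leq1$, and that $M\geq2$ bounds $1/r$, $1/\ep$, $|u|$, $\|V_i\|$ and $\|(D_0+i)^{-1}\|_p$ for both families. Then, for each multi-index $k$, there is $k'=k'(k,p)$ such that
\[
\partial_u^k\Tr(\varphi\e^{-\ep D_u^2})=O(M^{k'}),\qquad
\partial_u^k\big(\Tr(\varphi\e^{-\ep D_u^2})-\Tr(\varphi\e^{-\ep D_u'^2})\big)=O(M^{k'}\e^{-r^2/20\ep}).
\]
\end{lem}

\begin{proof}
Take $p$ an integer. Write a Schwartz function as $g(x)=g_0(x)(x+i)^{-p}$. The derivatives of $g_0(D_u)$ are bounded in operator norm by Duhamel's formula. Those of $(D_u+i)^{-1}$ are bounded in $\mathcal S_p$ by the resolvent identity. So the trace norm of $\partial_u^kg(D_u)$ is at most a Schwartz seminorm of $g$ times a power of $M$. This proves the first estimate.

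Next, cut off the Fourier transform between $r/2$ and $r$, to write $\e^{-\ep x^2}=g_1+g_2$. Here $\hat g_1$ is supported in $(-r,r)$, and the seminorms of $g_2$ are $O(M^{k'}\e^{-r^2/20\ep})$. Bounded Lipschitz functions $\psi$ preserve the domain of $D_u$, and $\|[D_u,\psi]\|\leq\|d\psi\|_\infty$. Hence $\e^{isD_u}$ propagates with speed at most one \cite{MM}, and $g_1(D_u)\varphi=g_1(D_u')\varphi$.
\end{proof}

\begin{theo}\label{t4}
Let $\{U_v\}_{v\in V}$ be a wide cover of $Y$, such that all the $(U_\xi,f)$ are summable, and let the $h_\xi$ be compatible. Suppose that $M$ bounds $1/\ep$ and the norms $\|(D+i)^{-1}\|_p$ on the $U_\xi$. Then, for small $\ep$,
\[
\sum_{\xi\subset V}(-1)^{|\xi|}\delta_\ep(U_\xi,f)=O(M^{k'}\e^{-c/\ep}),
\]
where the constants depend only on $p$, $n$, $|V|$, $r$ and the Lipschitz constants of the partition of unity.
\end{theo}

\begin{proof}
Call a quantity \emph{negligible} if it satisfies a bound of this kind, and let $e$ denote the left side. On the \v Cech complex consider $d_u=d_0+u\partial$, where $d_0=\bigoplus(-1)^{|\xi|}d$. Let $\Theta(u)$ be $\log T_\ep$ of this complex, graded by total degree. Let $\check N$ be multiplication by $|\xi|$, and $k=\sum(-1)^{|\xi|}|\xi|\chi(U_\xi)$.

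\emph{Large $u$.} The operator $(\Xi\omega)_\xi=\sum_v\varphi_v\omega_{v\xi}$ satisfies $\partial\Xi+\Xi\partial=1$, and $d_0\Xi+\Xi d_0$ is bounded. Pairing $d_u\Xi+\Xi d_u$ with $\omega$ gives
\[
(u-C)\|\omega\|^2\leq2\|\Xi\|\,\|\omega\|\,\|D_u\omega\|.
\]
So $|D_u|\geq cu$ for large $u$, and $\Theta(1/\ep)$ is negligible. Since $d_u=u^{\check N}d_1u^{-\check N}$, the complex is acyclic for all $u>0$.

\emph{Small $u$.} We claim that
\begin{equation}\label{lim}
\lim_{u\to0}\Big(\Theta(u)+k\log u+\frac k2(\log\ep+\gamma)\Big)=e.
\end{equation}
Let $P$ be the projection on $\Ha=\ker\Delta_0$, and $G=d_0^\dagger\Delta_0^{-1}(1-P)$. The operator $G\partial$ is nilpotent. As in the homological perturbation lemma, define on $\Ha$
\[
\iota_u=(1+uG\partial)^{-1},\qquad\bar d_u=uP\partial\,\iota_u.
\]
From $d_0G+Gd_0=1-P$ we get $(1+uG\partial)d_u\iota_u=\bar d_u$, that is $d_u\iota_u=\iota_u\bar d_u$. Thus $\iota_u$ is a filtered chain map that induces the identity on $E_1$. Therefore the canonical element of $\det\Ha$ is that of the finite acyclic complex $(\Ha,\bar d_1)$, and
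\[
\log T(\Ha,\bar d_1)=-\sum_\xi(-1)^{|\xi|}\log|h_\xi|.
\]
Also $\bar d_u=u^{\check N}\bar d_1u^{-\check N}$, so $\log T(\Ha,\bar d_u)=\log T(\Ha,\bar d_1)-k\log u$.

Let $P_u$ be the spectral projection on the eigenvalues of $\Delta_u$ that tend to $0$. Then $P_u\iota_u$ is a chain isomorphism from $(\Ha,\bar d_u)$ onto the range of $P_u$, and it tends to the identity. So the logarithms of the torsions of these two finite complexes differ by $o(1)$. Since $\Phi(x)=\log x+\gamma+O(x)$, the small eigenvalues contribute to $\Theta(u)$ the number $\log T(\Ha,\bar d_u)$, plus the term of $\Theta(0)$ that comes from the kernel, plus $o(1)$. The other eigenvalues converge, with a uniform polynomial lower bound. Since
\[
\Theta(0)=\sum_\xi(-1)^{|\xi|}\log T_\ep(U_\xi)-\frac k2(\log\ep+\gamma),
\]
equation (\ref{lim}) follows.

\emph{Comparison of covers.} For $I\subset V$, replace $U_v$ by $Y$ for all $v\in I$. The new cover is wide, with the same partition of unity, and its intersections are the $U_{\xi\setminus I}$. Denote by $e_I$, $k_I$, $\Theta_I$ and $\Delta_{I,u}$ the corresponding objects. By $(*)$, $e_I=0$ for $I\neq\emptyset$. In the sum
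\[
\sum_I(-1)^{|I|}k_I=\sum_{I,\xi}(-1)^{|I|+|\xi|}|\xi|\,\chi(U_{\xi\setminus I})
\]
only $\xi=V$ survives the summation over $I$. That term is a multiple of the Euler characteristic of the \v Cech complex, so the sum is zero. Put
\[
g(u)=\sum_I(-1)^{|I|}\Str(\check N\e^{-\ep\Delta_{I,u}}).
\]
Then $g(0)=\sum(-1)^{|I|}k_I=0$. Lemma \ref{l4}, with $\A=\check N/u$, and equation (\ref{lim}) give
\[
e=\sum_I(-1)^{|I|}e_I=\sum_I(-1)^{|I|}\Theta_I(1/\ep)+\int_0^{1/\ep}g(u)\frac{du}u.
\]
Split $Y$ into Borel sets $B_v\subset\supp\varphi_v$. On the $r$-neighbourhood of $B_v$, the data for $I$ and for $I\cup v$ coincide. By Lemma \ref{l5}, $g'(u)$ is negligible for $0\leq u\leq1/\ep$. Hence so is the integral.
\end{proof}

\section{The analytic torsion of a cone}\label{s4}

\subsection{Part I} We prove Theorem \ref{t2}. By Lemma \ref{l1}, and by Lemma \ref{l7} of Appendix A, the positive spectrum of $W$ contributes to $\log T(C_lW)$ the number
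\[
-\frac12Z'(0)-\frac12Z(0)\log l+\sum_q(-1)^q\sum_{j=1}^mb_j(\beta_q)\Res_{s=j}\zeta_q(s).
\]
The zeta determinant of the sequence $j_{\nu,k}^2/l^2$ is $\sqrt{2\pi}\,l^{\nu+1/2}/(2^\nu\Gamma(\nu+1))$ \cite{Les1}. We use it with $\nu=|\beta_q-1|$. For $q\leq m/2$, pull-back to $C_lW$ multiplies the square norm of a harmonic form by $l^{2\nu}/2\nu$. So each harmonic $q$-form contributes to $\log T(C_lW)-\log|h|_{C_lW}+\log|h|_W$ the number $\frac12(-1)^q$ times
\[
\begin{cases}
\frac12\log2\pi-\log\Gamma(\nu)+(1-\nu)\log2+(q-\frac m2)\log l,&q\leq m/2,\\[2pt]
\frac12\log2\pi-\log\Gamma(\beta_q)-\nu\log2+(q-\frac m2)\log l,&q>m/2.
\end{cases}
\]
In both cases this exceeds the corresponding term of $A(W)$ by $\frac12\log2+(q-\frac m2)\log2l$. Adding up proves the theorem. \qed

\subsection{Part II} We prove Theorem \ref{t3}. Put $a=\sin\alpha$, $c=\cos\alpha$, $W=S^m_a$ and $h=1$. Then $|h|_{C_lW}^2=\Vol(C)$, and we define $A_m=A(W)$. By \cite{IT}, $\Lambda_q(W)$ consists of the numbers $\lambda=(x^2-\beta_q^2)/a^2$, where $x=k+\frac{m-1}2$ and $k\geq1$, with multiplicities
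\[
m_q(x)=\frac{2x\prod_{i=0}^{m-1}(x-\beta_i)}{q!\,(m-1-q)!\,(x^2-\beta_q^2)},\qquad0\leq q\leq m-1.
\]
So $\mu=\sqrt{x^2-c^2\beta_q^2}/a$, and $\Res_{s=j}\zeta_q$ is the coefficient of $x^{-1}$ in the expansion of $m_q(x)\mu^{-j}$ at infinity.

The sum $\sum_q(-1)^qg(\beta_q)/(q!\,(m-1-q)!)$ is $(-1)^{m-1}$ times the divided difference of $g$ at the nodes $\beta_q$. This divided difference is $1$ for $g=\beta^{m-1}$. It is $0$ for smaller powers, and also for $\beta^m$, since $\sum\beta_q=0$. Hence, for any formal series $G=\sum_{i\leq j}g_{ij}\beta^ix^{-j}$, and with brackets denoting coefficients,
\begin{equation}\label{dd}
[x^{-1}]\sum_q(-1)^qm_q(x)G(\beta_q,x)=2(-1)^{m-1}[\beta^{m-1}x^{-m}]\frac{G}{1-\beta^2/x^2}.
\end{equation}

Take $G=\sum b_j(\beta)\mu^{-j}$. Only the coefficient of $\beta^{j-1}$ in $b_j$ matters, and by Appendix A it is $(-1)^{j-1}/4j$. So the last sum in Theorem \ref{t2} equals
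\[
\frac{(-1)^{m-1}}2[w^m]\,\frac1{1-w^2}\log\Big(1+\frac{aw}{\sqrt{1-c^2w^2}}\Big).
\]
The even part of the logarithm is $\frac12\log\frac{1-w^2}{1-c^2w^2}$. Its odd part is $\int_0^aw(1-(1-t^2)w^2)^{-1/2}dt$. This gives $B_m$.

Next write $\mu+\beta_q=\sqrt\lambda\,\e^{\vartheta_q}$, so that $\sinh\vartheta_q=\beta_q/\sqrt\lambda$. The substitution $q\mapsto m-1-q$ preserves $\lambda$ and $m_q$, and it changes the sign of $\vartheta_q$.

Let $m$ be odd. Then $\e^{-s\vartheta_q}$ may be replaced by $\cosh s\vartheta_q$ in $Z(s)$. By (\ref{dd}) with $G=\vartheta^2$, the series $\sum(-1)^qm_q\lambda^{-s/2}\vartheta_q^2$ has no pole at $s=0$. Therefore
\[
Z(s)=\sum_q(-1)^q\sum_\lambda\lambda^{-s/2}+O(s^2).
\]
Since $\zeta(0,\Delta^{(q)})=-r_q$ in odd dimension, we get $Z(0)=-m$ and $\kappa=0$. Moreover $-\frac12Z'(0)$ and $\log|h|_W$ both equal $\frac m2\log a$ plus a constant. So $A_m$ does not depend on $a$, and it vanishes by Corollary \ref{c1}.

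Let $m=2p$. Then
\[
Z(s)=-2\sum_{q<p}(-1)^q\sum_xm_q(x)\lambda^{-s/2}\sinh s\vartheta_q.
\]
The summand, divided by $s$, has an expansion in the powers $x^{-s+2i}$, with $i$ an integer, and there is no term $x^{-s-1}$. Hence $Z(0)=0$, $\kappa=0$, and
\[
-\frac12Z'(0)=\sum_x\sum_{q<p}(-1)^qm_q(x)\vartheta_q,
\]
where the polynomial part of the summand is summed by the Hurwitz zeta function.

We differentiate in $a$. We have $\partial_a\vartheta_q=\beta_q/\sqrt{x^2-c^2\beta_q^2}$. For $q=p-j$ we have $\beta_q=-x_j$, and
\[
2x_j\Pi'(x_j^2)=(-1)^{p-j}(p-j)!\,(p+j-1)!.
\]
So the derivative of the summand is $-I(x)$, where
\[
I(x)=\sum_{j=1}^p\frac{\Pi(x^2)}{(x^2-x_j^2)\Pi'(x_j^2)}\Big(1-\frac{c^2x_j^2}{x^2}\Big)^{-1/2}.
\]
This is the value at $w=x^2$ of the Lagrange polynomial of $(1-c^2w/x^2)^{-1/2}$, with nodes $x_j^2$. For a function $g(v)$ put $\langle g\rangle=\frac2\pi\int_0^{\pi/2}g(c^2\sin^2\theta)d\theta$. Then
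\[
(1-c^2w/x^2)^{-1/2}=\langle(1-vw/x^2)^{-1}\rangle,\qquad1/a=\langle(1-v)^{-1}\rangle.
\]
Interpolating the simple fraction gives
\[
I(x)=\Big\langle\frac{1-v^pE_x(v)}{1-v}\Big\rangle,\qquad E_x(v)=\prod_{j=1}^p\frac{x^2-x_j^2}{x^2-vx_j^2}.
\]
The Hurwitz sum of $1$ over $x=p+\frac12,p+\frac32,\dots$ is $-p$, and $\partial_a\log|h|_W=p/a$. Therefore
\[
\partial_aA_{2p}=-\sum_{x>p}\big(I(x)-I(\infty)\big)+pI(\infty)-\frac pa=-\Big\langle\frac{\Psi(v)}{1-v}\Big\rangle,
\]
where
\[
\Psi(v)=v^p\Big(p+\sum_{x>p}\big(1-E_x(v)\big)\Big).
\]
For $0<v<1$ and $x>p$ we have $0<E_x(v)<1$. So $A_{2p}$ is strictly decreasing, and it vanishes at $a=1$ by Corollary \ref{c1}.

It remains to integrate. Since $E_{x_j}=0$, we have $\Psi(v)=v^p\sum(1-E_x(v))$, summed over all $x=\frac12,\frac32,\dots$. Partial fractions give
\[
1-E_x(v)=-v^{1-p}\sum_j\frac{\Pi(vx_j^2)}{\Pi'(x_j^2)(x^2-vx_j^2)}.
\]
Using $\sum_x(x^2-z^2)^{-1}=\pi\tan(\pi z)/2z$, we find
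\[
\Psi(y^2)=\pi y\sum_{j=1}^p\frac{(-1)^{p-j+1}\Pi(x_j^2y^2)\tan(\pi x_jy)}{(p-j)!\,(p+j-1)!}.
\]
Finally, the substitution $y=\sqrt{1-t^2}\sin\theta$ and Fubini's theorem give
\[
A_{2p}=\frac2\pi\int_0^c\frac{\Psi(y^2)}{1-y^2}\int_a^{\sqrt{1-y^2}}\frac{dt}{\sqrt{1-y^2-t^2}}\,dy,
\]
which is the stated formula. \qed

\section{The higher depth cases}\label{s5}

We first study the heat kernel of a normal cone, by an inclusion and exclusion over the faces in the spirit of \cite{Che2}. Let $\Delta_{t,u}$ be the Laplacian of $(C_\sigma,t|z|^2/2+u\ell_\sigma)$, for $0<t\leq1$ and $0\leq u\leq1$.

\begin{lem}\label{l6}
The functions $t^{n_\sigma}\Tr\e^{-\Delta^{(q)}_{t,u}}$ and $t\Str(\ell_\sigma\e^{-\Delta_{t,u}})$ extend smoothly to $[0,1]^2$. Moreover $\Tr(|z|^2\e^{-\Delta_{t,u}})$ is finite.
\end{lem}

\begin{proof}
Let $k_\sigma$ be the measure $\varphi\mapsto\sum_q\varkappa^q\Tr(\varphi\e^{-\Delta^{(q)}_{t,u}})$ on $C_\sigma$, where $\varkappa$ is an indeterminate. It is absolutely continuous. For an $n$-simplex $\rho\supset\sigma$, let $\rho_\sigma$ be the corresponding simplicial cone in $C_\sigma$.

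Let $\sigma\subset\xi\subset\rho$ and $j=|\xi|-|\sigma|$. The quotient of $X_\xi$ by the directions of $\sigma$ is a cone $\R^j\times C_\xi$ that contains $\rho_\sigma$. In the coordinates $z=(y,z')$, the function $t|z|^2/2+u\ell_\sigma$ extends to it as
\[
\frac t2|y-y_\xi|^2+\frac t2|z'|^2+u\ell_\xi(z')+{\rm const},\qquad y_\xi=\frac ut(c_\xi-c_\sigma).
\]
By Mehler's formula, the measure of this cone is $w^jG_{\xi/\sigma}\otimes k_\xi$, where
\[
w=\frac{1+\varkappa\e^{-2t}}{1-\e^{-2t}},\qquad G_{\xi/\sigma}=\frac{\nu^j}{\pi^{j/2}}\e^{-\nu^2|y-y_\xi|^2}dy,\qquad\nu=\sqrt{t\tanh t}.
\]
Note that $\nu/t$ is smooth and positive on $[0,1]$.

On the ball of radius $R\geq1$ of any of these cones, the operator $D$ depends affinely on $(t,u)$. The constant $M$ of Lemma \ref{l5} can be taken to be $O(R)$, by scaling. Apply that lemma to the balls of radii $R,2R,4R,\dots$, and, for fixed $t>0$, to these balls and the whole cone. It follows that, on the unit ball around $z$, each of the measures extends smoothly to $(t,u)\in[0,1]^2$ in the total variation norm, with derivatives bounded by powers of $1+|z|$. It also follows that the second estimate of Lemma \ref{l5} holds for these measures, with $M=O(1+|z|+r)$.

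Define on $\rho_\sigma$ the signed measure
\[
\bar k_\sigma=\sum_{\sigma\subset\xi\subset\rho}(-w)^{|\xi|-|\sigma|}G_{\xi/\sigma}\otimes k_\xi.
\]
A point $z\in\rho_\sigma$ has a coordinate $x_v\geq c|z|$, with $v\in\rho\setminus\sigma$. The cones for $\xi$ and $\xi\cup v$ coincide where $x_v>0$, hence on a ball of radius $c'|z|$ around $z$. So the terms cancel in pairs, and $\bar k_\sigma$, with all its derivatives in $(t,u)$, has total variation $O(\e^{-c''|z|^2})$ on the unit ball around $z$. Since $G_{\xi/\sigma}\otimes G_{\xi'/\xi}=G_{\xi'/\sigma}$, M\"obius inversion gives
\[
k_\sigma=\sum_{\sigma\subset\xi\subset\rho}w^{|\xi|-|\sigma|}G_{\xi/\sigma}\otimes\bar k_\xi\qquad\text{on }\rho_\sigma.
\]

Let $\varphi$ be a homogeneous polynomial of degree $i$ on $\rho_\sigma$. For fixed $z'\in\rho_\xi$, the set of the $y$ with $(y,z')\in\rho_\sigma$ is a fixed cone, translated by a linear function of $z'$. Hence
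\[
J(z',y_0)=\pi^{-j/2}\int_{(y,z')\in\rho_\sigma}\varphi(y,z')\,\e^{-|y-y_0|^2}dy
\]
is smooth, with derivatives of polynomial growth. Rescaling $y$ by $\nu$, we obtain
\[
\int_{\rho_\sigma}\varphi\,dk_\sigma=\nu^{-i}\sum_\xi w^{|\xi|-|\sigma|}\int_{\rho_\xi}J(\nu z',\nu y_\xi)\,d\bar k_\xi(z').
\]
The last integrals are smooth on $[0,1]^2$, because $\nu y_\xi$ is. Now $tw$ is smooth, and $w=1$ for $\varkappa=-1$. The three claims follow by taking $\varphi=1$, $\ell_\sigma$ and $|z|^2$.
\end{proof}

\begin{corol}\label{c2}
The links $L_\sigma$ of positive dimension are admissible, and so is every compact piecewise spherical pseudomanifold of positive dimension. Moreover, for every $\sigma$,
\[
\delta_\ep(C_\sigma,|z|^2/2)=\sum_{j=1}^na_{\sigma,j}\ep^{-j}+b_\sigma(\log\ep+\gamma)+A(L_\sigma)+O(\ep).
\]
\end{corol}

\begin{proof}
By scaling, $\Delta_{t,0}$ is unitarily equivalent to $t\Delta_{1,0}$. So the heat traces of the Gaussian cone have expansions in integer powers of $t$, starting from $t^{-n_\sigma}$. Summing the geometric series in Lemma \ref{l1}, and using induction on $q$, we see that $\sum_{\Lambda_q(L_\sigma)}\e^{-t\mu}$ has such an expansion, starting from $t^{-\dim L_\sigma}$. The Mellin transform gives admissibility. Every piecewise spherical pseudomanifold is the link of the apex of its cone. The expansion of $\delta_\ep$ follows from (\ref{dep}), and its constant term from (\ref{exp}) and Corollary \ref{c1}.
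\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Take $f=tQ/2$ on all the $X_\sigma$, with $t=\ep^k$ for a large fixed $k$. Use the element $h_{\sigma\cup\xi}$ on $U_{\sigma,\xi}$, and $h_X$ on $X$. For each $\sigma$ these elements are compatible: by definition if $\sigma=\emptyset$, and by Lemma \ref{l3} and $(*)$, with $v\in\sigma$, otherwise. By Lemma \ref{l3} and Theorem \ref{t4},
\[
\delta_\ep(X_\sigma,f)=-\sum_{\xi\neq\emptyset}(-1)^{|\xi|}\delta_\ep(U_{\sigma,\xi},f)+O(\ep).
\]
Multiply by $(-1)^{|\sigma|}$ and sum over $\sigma\in K\cup\{\emptyset\}$. For each $\xi\neq\emptyset$ the terms on the right cancel in pairs, by (\ref{BG}). Thus
\begin{equation}\label{main}
\delta_\ep(X,f)=\sum_{\sigma\in K}(-1)^{\dim\sigma}\delta_\ep(X_\sigma,f)+O(\ep).
\end{equation}

On the left, $Q$ is bounded, and $\Tr\e^{-\ep\Delta}$ is bounded by a power of $1/\ep$, uniformly in $t\leq1$. By Lemma \ref{l4}, $\delta_\ep(X,f)=\delta_\ep(X,0)+O(\ep)$ if $k$ is large enough.

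On the right, we use (\ref{Q}), the product rule and scaling. The constant in (\ref{Q}) contributes $O(t)$, and we get
\[
\delta_\ep(X_\sigma,f)=F_\sigma(t\ep,t\sqrt\ep)+\chi(C_\sigma)\dim\sigma\ \delta_{t\ep}(\R,y^2/2)+O(t),
\]
where $F_\sigma(t,u)=\delta_1(C_\sigma,t|z|^2/2+u\ell_\sigma)$. By Lemmas \ref{l4} and \ref{l6}, the function $t\,\partial_uF_\sigma$ is smooth on $[0,1]^2$. If $e_\sigma$ is its value at the origin, then
\[
F_\sigma(t,u)-F_\sigma(t,0)=e_\sigma\frac ut+O\Big(\frac{u(u+t)}t\Big).
\]
Consequently
\[
F_\sigma(t\ep,t\sqrt\ep)=\delta_{t\ep}(C_\sigma,|z|^2/2)+e_\sigma\ep^{-1/2}+O(t).
\]

We insert the expansions of Corollary \ref{c2}. The one for $\R$ has constant term zero. Equation (\ref{main}) becomes
\[
\delta_\ep(X,0)=\sum_\sigma(-1)^{\dim\sigma}A(L_\sigma)+e\,\ep^{-1/2}+P(\ep^{k+1})+O(\ep),
\]
where $P(x)=\sum_{j=1}^na_jx^{-j}+b(\log x+\gamma)$, and where $e$ and $P$ do not depend on $k$. Comparing two values of $k$ shows that $P=0$. So $\delta_\ep(X,0)$ has an expansion (\ref{exp}). Hence $T(X)$ is defined, and the constant term is $\log T(X)-\log\tau(X)$.
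\end{proof}

We conclude with two examples, with $F=\R$ and $h_\sigma=1$. For an arc of length $\theta$ we have $Z(s)=(\pi/\theta)^{-s}\zeta_R(s)$, and $A=\frac14\log(2\pi/\theta)$. For a circle $A=0$. So a piecewise flat surface with boundary angles $\theta_i$ satisfies
\[
\log T=\log\tau+\frac14\sum_i\log\frac\pi{\theta_i}
\]
(compare \cite{Kal}). For the regular polygons inscribed in the cone over $S^1_{\sin\alpha}$, the last term tends to $\frac12\sin\alpha$, the term found in \cite{HS1}.

Next let $X$ be the quotient of the unit flat torus $T^3$ by $\pm1$. It has eight singular points, with link $\R P^2$. For this link $Z(s)=2^{1-s}\zeta_R(s)$ and $A=-\frac14\log2$, so Theorem \ref{t1} gives $T=\tau/4$. This can be checked directly. Fourier series give $T=1$. The integral cohomology is generated by $1$, of norm $2^{-1/2}$, by the three orthogonal forms $2dx_i\wedge dx_j$, of norm $2^{1/2}$, and by $H^3(X;\mathbb Z)=\mathbb Z/2$. Hence $\tau=2^{-1/2}\cdot2^{3/2}\cdot2=4$.

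\section{Appendix A}

We give the computation with Bessel functions used in Section \ref{s4}. The method is that of \cite{Spr1,Ver}. Put $\varrho=\sqrt{\mu^2+z^2}$ and $w=\mu/\varrho$. The function $y=zI'_\mu(z)/I_\mu(z)$ satisfies $zy'+y^2=\varrho^2$. This equation has the formal solution $\sum y_k$, where
\[
y_0=\varrho,\qquad2\varrho\,y_k=-zy_{k-1}'-\sum_{i=1}^{k-1}y_iy_{k-i}.
\]
Thus $y_1=-\frac12(1-w^2)$, and for $k\geq1$ the term $y_k$ is $\varrho^{1-k}(1-w^2)$ times a polynomial in $w^2$. Define polynomials $P_j(w)=\sum_{k\geq j}P_{jk}(\beta)w^k$ and $b_j(\beta)$ by
\begin{gather*}
\log\Big(\beta+\sum_ky_k\Big)=\log\varrho+\sum_{j\geq1}\mu^{-j}P_j(w),\\
b_j(\beta)=\frac14\sum_kP_{jk}(\beta)\Big(\psi\Big(\frac k2\Big)-2\psi(j)-\gamma\Big),
\end{gather*}
where $\psi=\Gamma'/\Gamma$. Then $P_j(1)=-(-\beta)^j/j$. The degree of $P_j$ in $\beta$ is $j$, and its term in $\beta^{j-1}$ is $-\frac12(-\beta)^{j-1}(w^j-w^{j+2})$. So the coefficient of $\beta^{j-1}$ in $b_j$ is $(-1)^{j-1}/4j$.

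\begin{lem}\label{l7}
Let $W$ be admissible, $\beta=\beta_q$, and $Z_q(s)=\sum_{\Lambda_q(W)}(\mu+\beta)^{-s}$. Then the function $\mathcal D(s)=\sum_{\Lambda_q(W)}\sum_k(\hat j_{\mu,k}^{-2s}-j_{\mu,k}^{-2s})$ is regular at $s=0$, and
\[
\mathcal D(0)=\frac12Z_q(0),\qquad\mathcal D'(0)=Z_q'(0)-2\sum_{j=1}^mb_j(\beta)\Res_{s=j}\zeta_q(s).
\]
\end{lem}

\begin{proof}
Let $\bar y=\sum_{k\leq m}y_k$. The difference $y-\bar y$ vanishes at $z=0$, and
\[
z(y-\bar y)'+(y+\bar y)(y-\bar y)=O(\varrho^{1-m}(1-w^2)).
\]
For large $\mu$ we have $y+\bar y\geq\varrho/2$. Comparison with multiples of $\varrho^{-m}(1-w^2)$ gives $y-\bar y=O(\varrho^{-m}(1-w^2))$. Hence the remainder
\[
e_\mu(z)=\log(\beta+y)-\log\varrho-\sum_{j\leq m}\mu^{-j}P_j(w)
\]
satisfies $e_\mu(z)=O(\varrho^{-m-1})$ and $e_\mu(z)-e_\mu(0)=O(\mu^{-m-1}(1-w^2))$.

The two sequences of zeros interlace. By the Hadamard products, for $0<\Re s<1$,
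\begin{align*}
\sum_k(\hat j_{\mu,k}^{-2s}-j_{\mu,k}^{-2s})&=\frac{\sin\pi s}\pi\int_0^\infty z^{-2s}\partial_z\log(\beta+y)\,dz\\
&=\frac{\mu^{-2s}}2-\sum_{j\leq m}\sum_kP_{jk}\frac{\Gamma(s+\frac k2)}{\Gamma(s)\Gamma(\frac k2)}\mu^{-2s-j}+E_\mu(s).
\end{align*}
Integration by parts gives
\begin{align*}
E_\mu(s)=\frac{\sin\pi s}\pi\Big(&-e_\mu(0)\mu^{-2s}+2s\int_0^\mu z^{-2s-1}\big(e_\mu(z)-e_\mu(0)\big)dz\\
&+2s\int_\mu^\infty z^{-2s-1}e_\mu(z)\,dz\Big).
\end{align*}
So $\mu^{2s}E_\mu(s)=O(\mu^{-m-1})$ for $-\frac14\leq\Re s\leq\frac12$, with $E_\mu(0)=0$ and $E_\mu'(0)=-e_\mu(0)$.

Interlacing, and the bound $\hat j_{\mu,1}^2\geq\lambda$ given by the quadratic form, show that $E_\mu$ is holomorphic for $\Re s>0$, and that $\mu^{2s}E_\mu(s)=O(1)$ on every strip $\frac12\leq\Re s\leq s_1$. All the constants grow at most exponentially in ${\rm Im}\,s$. By the three lines theorem, with $s_1$ large, $\sum E_\mu(s)$ converges locally uniformly for $\Re s>-\frac14$. Therefore
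\[
\mathcal D(s)=\frac12\zeta_q(2s)-\sum_{j\leq m}\sum_kP_{jk}\frac{\Gamma(s+\frac k2)}{\Gamma(s)\Gamma(\frac k2)}\zeta_q(2s+j)+\sum_\mu E_\mu(s).
\]

Write $\zeta_q(s+j)=R_j/s+F_j+O(s)$. Expanding at $s=0$ gives $2\mathcal D(0)=\zeta_q(0)-\sum P_j(1)R_j$, and
\[
\mathcal D'(0)=\zeta_q'(0)-\sum_jP_j(1)F_j-\frac12\sum_{j,k}R_jP_{jk}\Big(\gamma+\psi\Big(\frac k2\Big)\Big)-\sum_\mu e_\mu(0).
\]
On the other hand, the binomial expansion of $(\mu+\beta)^{-s}$ up to order $m$ gives $Z_q(0)=\zeta_q(0)-\sum P_j(1)R_j$, and
\[
Z_q'(0)=\zeta_q'(0)-\sum_jP_j(1)\big(F_j+(\gamma+\psi(j))R_j\big)-\sum_\mu e_\mu(0).
\]
The lemma follows by subtraction.
\end{proof}

\end{document}
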